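\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\allowdisplaybreaks
\calclayout

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\bC{\mathbb{C}}
\def\bE{\mathbb{E}}
\def\bF{\mathbb{F}}
\def\bN{\mathbb{N}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cZ{\mathcal{Z}}
\def\bA{\mathbf{A}}
\def\one{\mathbf{1}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\diff}{\mathrm{d}}

\title[Optimal sample complexity for inverse problems]{Compressed sensing for inverse problems with optimal sample complexity}
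\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Alberti, Felisi, Santacesaria and Trapasso showed that an ill-posed linear inverse problem with an $s$-sparse unknown in dimension $M$ can be stably solved from about $\tau_0\log^3\tau_0\log M$ random Hilbert-valued measurements, where $\tau_0$ is $s$ times a coherence factor. For the weights used in their applications, we lower this number to $\tau\log s\log(eM/s)$ with $\tau\le\tau_0$, and we prove that this is optimal for uniform recovery. The result needs weaker assumptions on the coherence, on the sampling density and on the truncation error. Its core is a restricted isometry theorem with $\delta^{-2}\tau\log s\log(eM/s)$ samples. For orthonormal systems bounded by $K$ one has $\tau=K^2s$, and the bound is sharp in $\delta$, $K$, $s$ and $M$ simultaneously. Even for Fourier matrices, it improves the dependence on $\delta$ in the recent theorem of Burstein, Iosevich and Krause. We give applications to tomography, deconvolution, source recovery and magnetic resonance imaging.
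\end{abstract}

\maketitle

\section{Introduction}

Compressed sensing recovers a sparse signal from a number of random measurements that is proportional to its sparsity, up to logarithms \cite{CT,Don,FR}. Alberti, Felisi, Santacesaria and Trapasso \cite{AFST1,AFST2} carried this principle over to ill-posed inverse problems. In their framework the forward map smooths by $b$ derivatives, and a single measurement may be an element of a Hilbert space, such as a full tomographic projection. The signal is reconstructed in the $M$-dimensional span of the dictionary elements up to a scale $j_0$. Their main result \cite[Theorem 2.4]{AFST2} requires
\begin{equation}\label{eq:old}
m\gtrsim\tau_0\max\{\log^3\tau_0\log M,\log(1/\gamma)\},\qquad
\tau_0=B^2\,2^{2(b-d)j_0}\,2^{2(1-\zeta)bj_0}\,s
\end{equation}
samples. Here $s$ is the sparsity, $\gamma$ is the failure probability, $B$ and $d$ describe the coherence, and $\zeta\in[0,1]$ selects the weights in the $\ell^1$ penalty. The three applications in \cite{AFST2} all use $\zeta=1$.

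The logarithms in \eqref{eq:old} come from the restricted isometry property, for which more is known when the measurements are scalar. For orthonormal and Riesz systems bounded by $K$, the works \cite{CT,RV,Bou,HR,BDJR,ABG} lead to $K^2s\log^2(K^2s)\log M$ samples at fixed distortion. Burstein, Iosevich and Krause \cite{BIK} recently treated square matrices with orthogonal columns and unimodular entries. They showed that $\delta^{-5}s\log(s/\delta)\log(eM/s)$ random rows, up to a constant, give distortion $\delta$. For fixed $\delta$ this matches the lower bound of B\l asiok, Lopatto, Luh, Marcinek and Rao \cite{BLLMR}. They remark that $\delta^{-5}$ can be lowered to $\delta^{-2}\log(2/\delta)$, and leave the sharp dependence on $\delta$ open. Inverse problems fall outside their setting: the measurements may be infinite-dimensional, and $K$ may grow exponentially with $j_0$.

This paper contains three results.
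\begin{itemize}
\item Theorem~\ref{thm:main} replaces \eqref{eq:old}, for $\zeta=1$, by
\[
m\gtrsim\tau\max\{\log s\log(eM/s),\log(1/\gamma)\}.
\]
The parameter $\tau\le\tau_0$ involves the sum of the $s$ largest squared coherences, instead of $s$ times the largest one. For general $\zeta$, the product of the two exponential factors in $\tau_0$ is replaced by their maximum. We need no lower bound on the sampling density and no pointwise bound on the truncation error. The decoder is convex, does not use the noise level, and tolerates grossly corrupted samples.

\item Theorem~\ref{thm:rip} gives the restricted isometry property for Hilbert-valued measurements with $\delta^{-2}\tau\log s\log(eM/s)$ samples. Neither $\delta$ nor the coherence appears inside the logarithms.

\item Theorem~\ref{thm:lower} and Proposition~\ref{prop:kappa} give matching lower bounds. In particular, for independently drawn rows they show that the dependence on $\delta$ above is the sharp one.
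\end{itemize}

The main new step is a recursive version of Maurey's empirical method. We sample the signal, replace it by its posterior mean given the sample, and repeat with a sample of half the size. This produces a martingale along which the information costs telescope (Lemma~\ref{lem:info}). The construction never looks at the measurements, so their dimension plays no role.

Several ingredients are borrowed. Maurey's method is the basis of \cite{RV}, and decompositions by amplitude appear in \cite{Bou,HR,BDJR}. The use of one relative entropy budget of size $\log(eM/s)$ for all scales is due to \cite{BIK}, where it is implemented by mirror descent and by counting corrections among the sampled rows; see \cite{vH} for a related use of convexity. Bounds on suprema through mutual information come from \cite{RZ}, their chained versions from \cite{AAV,ZTL}, and a Bayesian approach to Gaussian suprema is developed in \cite{Zad}. Our decoder combines the square-root LASSO \cite{BCW,ABB} with a corruption variable \cite{NT}, in the spirit of \cite{MNW}. The passage from a product to a maximum parallels the removal of the upper Riesz constant in \cite{ABG}. The lower bound refines the subspace obstruction of \cite{BLLMR}.

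Section~\ref{sec:setting} describes the model and states the results, and Section~\ref{sec:appl} applies them to the problems of \cite{AFST1,AFST2}. The proofs are in Section~\ref{sec:proofs}. Appendix~\ref{app} lists the standard probabilistic facts that they use.

\section{Setting and main results}\label{sec:setting}

\subsection{Sparsity}
Let $\Gamma$ be an at most countable set of pairs $(j,n)$, with finitely many pairs at each scale $j\in\bN=\{0,1,\dots\}$. We fix $j_0\in\bN$ and put
\[
\Lambda=\{(j,n)\in\Gamma: j\le j_0\},\qquad M=|\Lambda|.
\]
Let $P$ be the projection of $\ell^2(\Gamma)$ onto $\ell^2(\Lambda)\cong\bC^M$, and let $P^\perp=I-P$. We write $x_S$ for the vector that equals $x$ on $S$ and vanishes elsewhere. A vector is \emph{$s$-sparse} if it has at most $s$ nonzero entries, and $\sigma_s(x)_1=\inf_{|S|\le s}\|x_{S^c}\|_1$. Throughout, $s$ is an integer with $2\le s\le M$, and
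\[
T_s=\{z\in\bC^M:\|z\|_2\le1,\ \|z\|_1\le\sqrt s\}.
\]

\subsection{Setting}
The model is that of \cite{AFST2}, with weaker requirements on the errors.

\subsubsection*{Spaces and dictionary}
The signals lie in $\cH_1$ and the measurements in $\cH_2$, both separable complex Hilbert spaces. The dictionary $(\phi_{j,n})_{(j,n)\in\Gamma}$ is an orthonormal basis of $\cH_1$, with synthesis operator $\Phi^*x=\sum x_{j,n}\phi_{j,n}$.

\subsubsection*{Measurements}
A measure space $(\cD,\mu)$ indexes bounded operators $F_t\colon\cH_1\to\cH_2$. We assume that $(Fu)(t)=F_tu$ defines a map $F\colon\cH_1\to L^2_\mu(\cD;\cH_2)$. The points $t_1,\dots,t_m$ are drawn independently from a probability measure $\diff\nu=f_\nu\diff\mu$ with $f_\nu>0$, and the data are
\[
y_k=F_{t_k}\Phi^*x^\dagger+\varepsilon_k,\qquad k=1,\dots,m.
\]
The weighted residuals of $x\in\ell^2(\Lambda)$ are $\varrho_k(x)=f_\nu(t_k)^{-1/2}(F_{t_k}\Phi^*x-y_k)$.

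\subsubsection*{Noise and truncation error}
When the signal is fixed in advance, we assume that for some deterministic function $w\ge0$,
\begin{equation}\label{eq:noise}
\|\varepsilon_k\|\le w(t_k),\qquad\|w\|_{L^2(\mu)}\le\beta,\qquad\|P^\perp x^\dagger\|_2\le r.
\end{equation}
The noise may depend on all the samples. The choice $w=\beta f_\nu^{1/2}$ is the nonuniform noise model of \cite{AFST2}. Their uniform model, with $\|\varepsilon_k\|\le\beta_0$ and $f_\nu\ge c_\nu$, corresponds to $w=\beta_0$ and $\beta=\mu(\cD)^{1/2}\beta_0\le c_\nu^{-1/2}\beta_0$.

\subsection{Abstract result}
Fix $b\ge0$ and $\zeta\in[0,1]$, and put
\[
W=\diag(2^{bj})_{(j,n)\in\Gamma},\qquad\kappa=2^{2(1-\zeta)bj_0}.
\]
Thus $\kappa=1$ when $\zeta=1$. The first assumption is the weak quasi-diagonalization property of \cite{AFST2}.

\begin{assumption}\label{ass:qd}
There are constants $0<c_-\le c_+$ such that
\begin{align*}
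\|F\Phi^*x\|^2&\le c_+\|W^{-1}x\|_2^2,\qquad x\in\ell^2(\Gamma),\\
\|F\Phi^*x\|^2&\ge c_-\|W^{-1}x\|_2^2,\qquad x\in\ell^2(\Lambda).
\end{align*}
\end{assumption}

\begin{assumption}\label{ass:coh}
For some $\tau>0$, the \emph{$s$-term coherence bound}
\[
\kappa\sum_{(j,n)\in S}2^{2\zeta bj}\|F_t\phi_{j,n}\|^2\le\tau f_\nu(t)
\]
holds for all $t\in\cD$ and all $S\subset\Lambda$ with $|S|\le s$.
\end{assumption}

The coherence bound assumed in \cite{AFST2} is
\begin{equation}\label{eq:oldcoh}
\|F_t\phi_{j,n}\|\le B\,2^{-dj}f_\nu(t)^{1/2},\qquad B\ge1,\quad 0\le d\le b.
\end{equation}
Since $2^{2(\zeta b-d)j}$ is largest at $j=0$ or at $j=j_0$, it implies Assumption~\ref{ass:coh} with
\begin{equation}\label{eq:tau}
\tau=B^2\max\{2^{2(b-d)j_0},\,2^{2(1-\zeta)bj_0}\}\,s\le\tau_0.
\end{equation}

The reconstruction $\widehat x$ is the first component of any solution of
\begin{equation}\label{eq:decoder}
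\min_{\substack{x\in\ell^2(\Lambda)\\ o\in\cH_2^m}}\
\frac1{60}\sqrt{\frac{c_-}{\kappa s}}\,\|W^{-\zeta}x\|_1
+\Big(\frac1m\sum_{k=1}^m\|\varrho_k(x)-o_k\|^2\Big)^{1/2}
+\sqrt{\frac{\tau}{c_-}}\,\frac1m\sum_{k=1}^m\|o_k\|.
\end{equation}
The functional is convex, continuous and coercive, so solutions exist.

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:qd} and~\ref{ass:coh} hold, and let $\gamma\in(0,1)$. There are constants $C_0,C_1>0$, depending only on $c_-$ and $c_+$, such that the following statements hold whenever
\begin{equation}\label{eq:m}
m\ge C_0\,\tau\max\{\log(\kappa s)\log(eM/s),\ \log(1/\gamma)\}.
\end{equation}

\medskip\noindent\textbf{Uniform recovery.}
With probability at least $1-\gamma$, for all $x^\dagger\in\ell^2(\Gamma)$, all data $y\in\cH_2^m$ and all $O\subset\{1,\dots,m\}$ with $|O|\le c_-m/(360\tau)$,
\begin{equation}\label{eq:uniform}
\|W^{-1}(Px^\dagger-\widehat x)\|_2\le3\,\frac{\sigma_s(W^{-\zeta}Px^\dagger)_1}{\sqrt{\kappa s}}+\frac{120}{\sqrt{c_-}}\,\eta,
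\end{equation}
where $\eta^2=\frac1m\sum_{k\notin O}\|\varrho_k(Px^\dagger)\|^2$.

\medskip\noindent\textbf{Recovery of a fixed signal.}
Fix $x^\dagger\in\ell^2(\Gamma)$ and assume \eqref{eq:noise}. With probability at least $1-\gamma$, for all $\alpha\in[0,1]$,
\begin{equation}\label{eq:fixed}
2^{\alpha bj_0}\|W^{-\alpha}(x^\dagger-\widehat x)\|_2\le3\cdot2^{\zeta bj_0}\frac{\sigma_s(W^{-\zeta}Px^\dagger)_1}{\sqrt s}+C_1(2^{bj_0}\beta+r).
\end{equation}
\end{theorem}

\begin{remark}
The cases $\alpha=\zeta$ and $\alpha=0$ of \eqref{eq:fixed} give the two estimates of \cite[Theorem 2.4]{AFST2}, for both noise models. In the uniform model, the term $c_\nu^{-1}r$ found there becomes $r$. Under \eqref{eq:oldcoh}, both $\tau$ and $\kappa s$ are at most $\tau_0$, so \eqref{eq:old} implies \eqref{eq:m} up to the constant.
\end{remark}

\begin{remark}\label{rem:bp}
The decoders of \cite{AFST2} minimize $\|W^{-\zeta}x\|_1$ under a quadratic constraint, and \eqref{eq:m} suffices for them as long as $Px^\dagger$ is feasible. Precisely, on the event of uniform recovery, \eqref{eq:uniform} holds for the minimizers under the constraint $\frac1m\sum_k\|\varrho_k(x)\|^2\le\eta^2$, for any $\eta$ such that $Px^\dagger$ satisfies it. If the constraint is unweighted and $f_\nu\ge c_\nu$, the same holds with $c_\nu^{-1/2}\eta$ in \eqref{eq:uniform}.
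\end{remark}

Feasibility may fail when $r>0$, which is the reason for the variable $o$ in \eqref{eq:decoder}.

\begin{example}[\textbf{A rare large truncation error}]
Let $j_0$ be large, $Q=2^{j_0+1}$, $m=M=j_0^2$, $s=2$, $\zeta=1$ and $\gamma=1/(2Q)$. Take $\cD=\bZ_Q$ with the uniform probability and $f_\nu=1$. Let $F_t\phi_{j,n}=2^{-j/2}e^{2\pi\mathrm i nt/Q}$, where $j=j_0$ for $0\le n<M$ and $j=j_0+1$ for $M\le n<Q$. Then $b=d=1/2$ and $B=c_\pm=1$, and \eqref{eq:old} holds. Let $x^\dagger$ vanish on $\Lambda$ and equal $Q^{-1/2}$ elsewhere, and take $\varepsilon_k=0$. We have $\|x^\dagger\|_2\le1$, $\sup_t|F_t\Phi^*x^\dagger|\le1$ and $F_0\Phi^*x^\dagger\ge1/2$.

With probability $1/Q>\gamma$ we have $t_1=0$. For a fixed $C$, the constraint $\frac1m\sum_k|\varrho_k(x)|^2\le C2^{-j_0}$ can be met, by polynomial interpolation. However, it forces $|F_0\Phi^*x|\ge1/4$, and hence $\|x\|_2\ge2^{j_0/2}/(4j_0)$. So the error of the constrained decoder is unbounded as $j_0\to\infty$, although $r=1$. The statement of \cite[Theorem 2.4]{AFST2} therefore needs an amendment when $r>0$ and $\gamma$ is small. By \eqref{eq:fixed}, the decoder \eqref{eq:decoder} does attain the estimate stated there.
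\end{example}

\subsection{Restricted isometry property}
Let $(e_i)$ be the canonical basis of $\bC^M$. We consider linear maps $A\colon\bC^M\to\cH_2$ such that
\begin{equation}\label{eq:cum}
\sum_{i\in S}\|Ae_i\|^2\le\tau\qquad\text{whenever }|S|\le s.
\end{equation}

\begin{theorem}\label{thm:rip}
Let $A_1,\dots,A_m$ be independent copies of a random map $A$ that satisfies \eqref{eq:cum} almost surely, and let $\delta,\gamma\in(0,1)$. Suppose that either
\begin{enumerate}[label=(\roman*)]
\item $\bE\|Az\|^2\le\|z\|_2^2$ for all $z$, and $\ell=\log s$; or
\item $\bE\|Ae_i\|^2\le\kappa'$ for all $i$ and some $\kappa'\ge1$, and $\ell=\log(\kappa's/\delta)$.
\end{enumerate}
There is an absolute constant $C$ such that, if
\[
m\ge C\delta^{-2}\tau\max\{\ell\log(eM/s),\ \log(1/\gamma)\},
\]
then with probability at least $1-\gamma$,
\[
\Big|\frac1m\sum_{k=1}^m\|A_kz\|^2-\bE\|Az\|^2\Big|\le\delta\qquad\text{for all $z\in T_s$ with $\bE\|Az\|^2\le1$.}
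\]
\end{theorem}

If $Az=\sum_iz_i\psi_i(t)$, where $t\sim\nu$ and the $\psi_i$ are orthonormal in $L^2(\nu)$ and bounded by $K$, then (i) applies with $\tau=K^2s$. For $s=M$, case (i) gives Rudelson's bound $m\gtrsim\delta^{-2}\tau\log M$ for sample covariance matrices \cite{Rud}.

\subsection{Optimality}

\begin{theorem}\label{thm:lower}
There are absolute constants $c,M_0>0$ with the following property. For all $K\ge1$ and $2\le s\le M$, there is an orthonormal system $\psi_1,\dots,\psi_M$ on a probability space, bounded by $K$, for which the maps $A_kz=\sum_iz_i\psi_i(t_k)$ behave as follows.
\begin{enumerate}[label=(\roman*)]
\item Let $0<\gamma\le1/2$ and $m\le cK^2s\max\{\log s\log(eM/s),\log(1/\gamma)\}$. With probability greater than $\gamma$, some $s$-sparse $z\ne0$ satisfies $A_kz=0$ for all $k$.
\item Let $M\ge M_0$, $0<\delta<1$ and $m\le c\,\delta^{-2}K^2s\log s\log(eM/s)$. With probability at least $1/2$, some $s$-sparse unit vector satisfies $\frac1m\sum_k|A_kz|^2<1-\delta$.
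\end{enumerate}
\end{theorem}

To view this as an inverse problem, put all indices at scale $j_0$ and set $F_t\phi_{j_0,i}=2^{-bj_0}\psi_i(t)$, with $K=B2^{(b-d)j_0}$ and $f_\nu=1$. Then $c_\pm=1$ and \eqref{eq:oldcoh} holds. No decoder can distinguish the vector in (i) from $0$. Hence, for $\zeta=1$, condition \eqref{eq:m} with $\tau$ as in \eqref{eq:tau} is necessary for uniform recovery, up to a constant. For $\zeta<1$, the other term of the maximum in \eqref{eq:tau} is needed too.

\begin{proposition}\label{prop:kappa}
Let $j_0\ge1$, $B\ge1$, $s\ge2$, $C>0$ and $m<B^2\kappa s/(8C^2)$. There is a model with $c_\pm=1$, satisfying \eqref{eq:oldcoh} with $d=b$, in which the following holds with probability at least $3/4$. No decoder achieves
\[
\|W^{-\zeta}(x-\widehat x)\|_2\le C\sigma_s(W^{-\zeta}x)_1/\sqrt s
\]
for all $x\in\ell^2(\Lambda)$ from exact data.
\end{proposition}

These lower bounds concern uniform recovery in the worst model allowed by the assumptions. We do not claim optimality for a fixed signal, for a specific forward map, or for the factor $\log(\kappa s)$ when $\zeta<1$.

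\subsection{Choice of the probability distribution}
Let $g_s(t)$ be the maximum over $S$ of the left-hand side in Assumption~\ref{ass:coh}. Every admissible $\tau$ is at least $\int g_s\,\diff\mu$, and this integral is at most $c_+\kappa M$. If $g_s>0$, equality is attained by taking $f_\nu$ proportional to $g_s$. This density depends on the sparsity. It is an instance of the Christoffel sampling principle \cite{ACD}.

\section{Applications}\label{sec:appl}

In this section $\zeta=1$, $j_0\ge1$, and the dictionary consists of sufficiently regular, compactly supported wavelets in the plane, so that $M\asymp4^{j_0}$. We take the verification of Assumption~\ref{ass:qd} and of \eqref{eq:oldcoh} from \cite{AFST1,AFST2}. The implicit constants depend on the model, but not on $j_0$, $s$ or $\gamma$.

\subsection{The sparse Radon transform}
Here $F_tu\in L^2(\bR)$ is the projection of $u$ at a uniformly distributed angle $t$. By \cite[Section 4]{AFST1}, we have $b=d=1/2$ and $B\asymp1$. Thus $\tau\asymp s$, and Theorem~\ref{thm:main} applies with
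\[
m\gtrsim s\max\{\log s\log(eM/s),\log(1/\gamma)\}
\]
angles. The first term improves on \eqref{eq:old} by a factor of order at least $\log^2s$.

\subsection{Deconvolution and inverse source problem}
In \cite[Sections 3 and 4]{AFST2}, $F_tu=(Uu)(t)$ with $t$ uniform in a planar domain $\cD$. For deconvolution, $U=(I-\Delta)^{-b/2}$ and $|\cD|\asymp j_0^2$. For the source problem, $U$ is the solution operator of a second order elliptic Dirichlet problem, $b=2$ and $|\cD|\asymp1$. In both cases, a function $u$ in the span of the wavelets of scale $j$ satisfies
\[
\|Uu\|_{L^2}\lesssim2^{-bj}\|u\|_{L^2},\qquad\|Uu\|_{H^2}\lesssim2^{(2-b)j}\|u\|_{L^2}.
\]
Agmon's inequality $\|v\|_\infty^2\lesssim\|v\|_{L^2}\|v\|_{H^2}$ gives $|F_tu|\lesssim2^{(1-b)j}\|u\|_{L^2}$. By duality, $\sum_n2^{2bj}|F_t\phi_{j,n}|^2\lesssim4^j$. We may therefore take
\[
\tau\asymp|\cD|\,4^{j_0}\qquad\text{for every }s,
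\]
whereas the corresponding parameter in \cite[Theorems 3.2 and 4.3]{AFST2} is larger by a factor of order at least $s$. The choice $s=M$ removes the sparsity term from \eqref{eq:fixed} and requires $m\gtrsim|\cD|4^{j_0}\max\{j_0,\log(1/\gamma)\}$. This is the count familiar from least squares \cite{CDL}, which the abstract theorem now contains.

\subsection{Ill-posed Fourier sampling}
In the model for magnetic resonance imaging of \cite[Section 5]{AFST2}, $\mu$ is the counting measure on a separated set $\cD\subset\bR^2$ of frequencies $|t|\lesssim2^{j_0}$, and $2^{2bj}|F_t\phi_{j,n}|^2\lesssim(1+|t|^2)^{-1}$. Since $|F_tu|\le\|Fu\|$, Assumption~\ref{ass:qd} and duality also give $\sum_\Lambda2^{2bj}|F_t\phi_{j,n}|^2\le c_+$. Hence $g_s(t)\lesssim s/(s+|t|^2)$. Summing over dyadic annuli, we find that the density $f_\nu(t)\propto(s+|t|^2)^{-1}$ allows $\tau\asymp s\log(eM/s)$. Thus
\[
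m\gtrsim s\log(eM/s)\max\{\log s\log(eM/s),\log(1/\gamma)\}
\]
samples suffice, compared with $j_0s\max\{j_0\log^3(j_0s),\log(1/\gamma)\}$ in \cite[Theorem 5.6]{AFST2}.

\section{Proofs}\label{sec:proofs}

In this section $\lesssim$ hides absolute constants only, and $H=\log(eM/s)\ge1$.

Suppose that $A$ satisfies \eqref{eq:cum}. We write $A=A'+A''$, where $A'$ retains the $s$ columns of largest norm and $A''$ retains the others. Then
\begin{equation}\label{eq:split}
\sum_i\|A'e_i\|^2\le\tau,\qquad\max_i\|A''e_i\|^2\le\tau/s,
\end{equation}
and consequently
\begin{equation}\label{eq:sup}
\|Az\|\le\sqrt\tau\,\big(\|z\|_2+\|z\|_1/\sqrt s\big),\qquad z\in\bC^M.
\end{equation}

\subsection{Proof of the chaining estimate}
Theorem~\ref{thm:rip} will follow from the next bound.

\begin{proposition}\label{prop:chain}
Let $A_1,\dots,A_m$ be deterministic maps satisfying \eqref{eq:cum}. Let $\cZ\subset T_s$ be finite and nonempty, and let $L\ge2$ be an integer. Put
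\[
\rho^2=\max_{z\in\cZ}\sum_k\|A_kz\|^2,\qquad V=2^{-L}s\max_i\sum_k\|A_ke_i\|^2.
\]
If $\xi$ is uniformly distributed on $\{\pm1\}^m$, then
\[
\bE\max_{z\in\cZ}\sum_k\xi_k\|A_kz\|^2\lesssim\sqrt{\tau H(L\rho^2+V)}+\sqrt V\min\big\{\rho,\sqrt{\tau\log|\cZ|}\big\}.
\]
\end{proposition}

We first construct the martingale. Let $z=z(\xi)\in\cZ$ be a maximizer. Let $\pi$ be the uniform probability on the set of $4M$ atoms
\[
\Omega=\{\sqrt{2s}\,\alpha e_i:\ \alpha\in\{\pm1,\pm\mathrm i\},\ 1\le i\le M\}.
\]
For a probability $q$ on $\Omega$, we write $\bar q=\sum_\omega q(\omega)\omega$ for its barycentre. Define
\[
p'(\sqrt{2s}\,\alpha e_i)=\frac{(\operatorname{Re}\bar\alpha z_i)_+}{\sqrt{2s}},\qquad p=p'+(1-\|p'\|_1)\pi.
\]
Since $z\in T_s$, we have $\|p'\|_1\le1$ and $\|p'\|_2^2\le1/(2s)$. Thus $p$ is a probability with $\bar p=z$. By Jensen's inequality, its relative entropy satisfies
\begin{equation}\label{eq:budget}
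\KL(p\|\pi)\le\log(4M\|p\|_2^2)\le2\log\big(1+\sqrt{2M/s}\big)\le2H.
\end{equation}

For $l\ge0$, let $Q_l(q)$ be the law of $(\omega_1,\dots,\omega_{2^l},g)$, where the components are independent, each $\omega_i$ has law $q$, and $g$ is Gaussian in $\bC^M=\bR^{2M}$ with mean $\bar q$ and covariance $(2^lH)^{-1}I$. The atoms will serve to estimate $A''\bar q$, and $g$ to estimate $A'\bar q$. We have
\begin{equation}\label{eq:channel}
\KL\big(Q_l(q)\|Q_l(q')\big)=2^l\Big(\KL(q\|q')+\frac H2\|\bar q-\bar q'\|_2^2\Big).
\end{equation}

Set $Y_{L+1}=z$ and $q_{L+1}=p$. For $l=L,L-1,\dots,0$, draw $Y_l$ from $Q_l(q_{l+1})$, conditionally on everything defined so far, and put
\[
q_l=\bE[p\mid Y_l].
\]
Finally, let $Y_{-1}$ be constant and $q_{-1}=\bE p$. Since $q_{l+1}$ is a function of $Y_{l+1}$,
\[
\xi\to Y_{L+1}\to Y_L\to\dots\to Y_0\to Y_{-1}
\]
is a Markov chain. Hence $q_l=\bE[p\mid Y_{-1},\dots,Y_l]$ is a martingale in increasing $l$, and $\bE[q_l\mid Y_{l'}]=q_{l'}$ for $l'\le l$. The same is true of
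\[
z_l=\bar q_l=\bE[z\mid Y_l].
\]
By convexity, $z_l\in T_s$ and $\sum_k\|A_kz_l\|^2\le\rho^2$.

The proposition rests on two lemmas, which we prove after it.

\begin{lemma}\label{lem:info}
The mutual informations $I_l=I(Y_{l+1};Y_l)$ satisfy $\sum_{l=0}^L2^{-l}I_l\le10H$.
\end{lemma}

\begin{lemma}\label{lem:incr}
Let $\lambda_l^2=2^{15}L\tau2^{-l}$ and $\varphi_l(a)=(\|a\|^2-\lambda_l^2)_+$ for $a\in\cH_2$. For $0\le l<L$,
\[
\sum_k\bE\,|\varphi_l(A_kz_{l+1})-\varphi_l(A_kz_l)|^2\lesssim2^{-l}\tau\rho^2+4^{-l}\tau V.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
By \eqref{eq:sup}, $\varphi_0(A_kz_0)=0$. Therefore the vector $(\|A_kz\|^2)_k\in\bR^m$ equals $\sum_{l=1}^LX_l+X'+R$, where
\begin{align*}
X_l&=\big(\varphi_l(A_kz_l)-\varphi_{l-1}(A_kz_{l-1})\big)_k,\\
X'&=\big(\min\{\|A_kz_L\|^2,\lambda_L^2\}\big)_k,\\
R&=\big(\|A_kz\|^2-\|A_kz_L\|^2\big)_k.
\end{align*}

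We have $0\le\varphi_l(a)-\varphi_{l-1}(a)\le\lambda_l^2\one_{\{\|a\|>\lambda_l\}}$. Summing a geometric series,
\[
\sum_{l=1}^L2^l|\varphi_l(A_kz_l)-\varphi_{l-1}(A_kz_l)|^2\le\lambda_0^2\sum_{l=1}^L\lambda_l^2\one_{\{\|A_kz_l\|>\lambda_l\}}\le2\lambda_0^2\max_l\|A_kz_l\|^2.
\]
By Doob's inequality, the right-hand side has mean at most $8\lambda_0^2\,\bE\|A_kz\|^2$. Together with Lemma~\ref{lem:incr}, this gives
\[
\sum_{l=1}^L2^l\,\bE\|X_l\|_2^2\lesssim\tau(L\rho^2+V).
\]
The vector $X_l$ is a function of $(Y_l,Y_{l-1})$. By the Markov property and data processing, $I(\xi;X_l)\le I(\xi;Y_l)\le I_l$. Now \eqref{eq:MI}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:info} yield
\[
\sum_{l=1}^L\bE\langle\xi,X_l\rangle\le\sum_{l=1}^L\sqrt{2I_l\,\bE\|X_l\|_2^2}\lesssim\sqrt{\tau H(L\rho^2+V)}.
\]
Likewise, $I(\xi;X')\le I_L\le10H2^L$ and $\|X'\|_2^2\le\lambda_L^2\rho^2$. Hence $\bE\langle\xi,X'\rangle\lesssim\sqrt{\tau HL}\,\rho$.

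It remains to treat $R$. Let $\widehat\omega$ be the average of the $2^L$ atoms in $Y_L$. Given $z$, these atoms are independent with mean $z$. Since the conditional expectation minimizes the mean square error,
\[
\sum_k\bE\|A_k(z-z_L)\|^2\le\sum_k\bE\|A_k(z-\widehat\omega)\|^2\le2^{-L}\max_{\omega\in\Omega}\sum_k\|A_k\omega\|^2=2V.
\]
Moreover, $|R_k|\le\|A_k(z-z_L)\|(\|A_kz\|+\|A_kz_L\|)$. By Cauchy--Schwarz, $\bE\langle\xi,R\rangle\le\bE\|R\|_1\le2\rho\sqrt{2V}$. By \eqref{eq:sup}, we also have $\bE\|R\|_2^2\le32\tau V$. Since
\[
I(\xi;R)\le I(\xi;z,Y_L)=I(\xi;z)\le\log|\cZ|,
\]
inequality \eqref{eq:MI} gives the alternative bound $\bE\langle\xi,R\rangle\le8\sqrt{\tau V\log|\cZ|}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:info}]
Put $h_l=\bE\big[\KL(q_l\|\pi)+\frac H2\|z_l\|_2^2\big]$. For $l'\le l$, conditioning on $Y_{l'}$ shows that $\bE[q_l(\omega)\log q_{l'}(\omega)]=\bE[q_{l'}(\omega)\log q_{l'}(\omega)]$ and $\bE\langle z_l,z_{l'}\rangle=\bE\|z_{l'}\|_2^2$. Thus
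\begin{equation}\label{eq:pyth}
h_l-h_{l'}=\bE\Big[\KL(q_l\|q_{l'})+\frac H2\|z_l-z_{l'}\|_2^2\Big]\ge0.
\end{equation}
By \eqref{eq:budget}, $0\le h_l\le h_{L+1}\le5H/2$.

Fix $0\le l\le L$. Let $Y'$ be conditionally independent of $Y_l$ given $Y_{l+1}$, and such that $(Y_{l+1},Y')$ has the law of $(Y_{l+1},Y_{l-1})$. By the chain rule,
\[
I_l\le I(Y_{l+1};Y',Y_l)=I(Y_{l+1};Y')+I(Y_{l+1};Y_l\mid Y').
\]
The first term equals $I(Y_{l+1};Y_{l-1})$. By data processing it is at most $I_{l-1}$, where $I_{-1}=0$.

For the second term, let $q'$ be the same function of $Y'$ as $q_{l-1}$ is of $Y_{l-1}$. Then $(q_{l+1},q')$ has the law of $(q_{l+1},q_{l-1})$. The law of $Y_l$ given $(Y_{l+1},Y')$ is $Q_l(q_{l+1})$. So \eqref{eq:golden}, \eqref{eq:channel} and \eqref{eq:pyth} give
\[
I(Y_{l+1};Y_l\mid Y')\le\bE\,\KL\big(Q_l(q_{l+1})\|Q_l(q')\big)=2^l(h_{l+1}-h_{l-1}).
\]
By induction, $I_l\le\sum_{i=0}^l2^i(h_{i+1}-h_{i-1})$. Therefore
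\[
\sum_{l=0}^L2^{-l}I_l\le2\sum_{i=0}^L(h_{i+1}-h_{i-1})\le2(h_{L+1}+h_L)\le10H.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:incr}]
Write $Y_l=(\omega_1,\dots,\omega_{2^l},g)$ and $\widehat\omega=2^{-l}\sum_i\omega_i$. Define
\[
u_k'=A_k'(g-z_{l+1}),\qquad u_k''=A_k''(\widehat\omega-z_{l+1}),\qquad u_k=u_k'+u_k'',
\]
and let $v_k=A_k(z_{l+1}-z_l)$. Given $Y_{l+1}$, the vectors $u_k'$ and $u_k''$ are independent and centred. By \eqref{eq:split}, each has conditional second moment at most $2\tau2^{-l}$. Hence
\begin{equation}\label{eq:var}
\bE[\|u_k\|^2\mid Y_{l+1}]\le4\tau2^{-l}.
\end{equation}
On the other hand, $u_k+A_kz_{l+1}$ is a function of $Y_l$, so it equals $\bE[u_k\mid Y_l]+A_kz_l$. It follows that
\begin{equation}\label{eq:v}
v_k=\bE[u_k\mid Y_l]-u_k,\qquad\bE[\|v_k\|^2\mid Y_l]\le\bE[\|u_k\|^2\mid Y_l].
\end{equation}

\smallskip\noindent\emph{Step 1: large values of $u_k$ and $v_k$.}
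Let $\theta=\lambda_l/32$, so that $\theta^2=32L\tau2^{-l}$. Put
\[
\Delta=\theta^42^{-L}V/\tau=2^{10}L^22^{-L}\,4^{-l}\tau V\lesssim4^{-l}\tau V.
\]
For a random family $a=(a_k)$ in $\cH_2$, let $[a]_\theta=\big(\sum_k\bE(\|a_k\|-\theta)_+^4\big)^{1/4}$. For each integer $n\ge2$,
\begin{equation}\label{eq:mom}
[a]_\theta^4\le\theta^{4-2n}\sum_k\bE\|a_k\|^{2n}.
\end{equation}

By \eqref{eq:khin} and \eqref{eq:split},
\[
\bE\|u_k'\|^{2n}\le\Big(\frac{2n}{2^lH}\sum_i\|A_k'e_i\|^2\Big)^n\le\Big(\frac{2n\tau}{2^lH}\Big)^n\frac1\tau\sum_i\|A_ke_i\|^2.
\]
Also, $\sum_{k,i}\|A_ke_i\|^2\le(M/s)2^LV\le e^H2^LV$. We take $n=\lceil LH\rceil\le2LH$ in \eqref{eq:mom} and obtain
\[
[u']_\theta^4\le\theta^4\,8^{-LH}e^H2^LV/\tau\le\Delta,
\]
where we used $e^H\le2^{LH}$ and $H\ge1$.

For $u_k''$, we symmetrize conditionally on $Y_{l+1}$ and apply \eqref{eq:khin}. Since $\|A_k''\omega\|^2\le2\tau$ on $\Omega$,
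\[
\bE\|u_k''\|^{2n}\le(4n)^n\,\bE\Big(4^{-l}\sum_{i=1}^{2^l}\|A_k''\omega_i\|^2\Big)^n\le(8n\tau2^{-l})^n\,\frac{\bE\|A_k\omega_1\|^2}{2\tau}.
\]
Here $\sum_k\|A_k\omega_1\|^2\le2^{L+1}V$. Taking $n=L$ in \eqref{eq:mom}, we get $[u'']_\theta^4\le\theta^44^{-L}2^LV/\tau=\Delta$.

Minkowski's inequality gives $[a+a']_{\theta+\theta'}\le[a]_\theta+[a']_{\theta'}$. By Jensen's inequality, conditional expectations do not increase $[\,\cdot\,]_\theta$. Hence $[u]_{2\theta}\le2\Delta^{1/4}$, and \eqref{eq:v} gives $[v]_{4\theta}\le4\Delta^{1/4}$. With $w_k=\max\{\|u_k\|,\|v_k\|\}$, we conclude that
\begin{equation}\label{eq:tail}
\sum_k\bE\big[w_k^4\one_{\{w_k>8\theta\}}\big]\le16\sum_k\bE(w_k-4\theta)_+^4\lesssim\Delta.
\end{equation}

\smallskip\noindent\emph{Step 2: the increment.}
Fix $k$, and write $a=A_kz_l$ and $a_+=A_kz_{l+1}=a+v_k$. The difference $|\varphi_l(a_+)-\varphi_l(a)|$ is at most $\|v_k\|(2\|a\|+\|v_k\|)$, and it vanishes unless $\|a\|+\|v_k\|>32\theta$. Distinguishing which of $\|a\|$ and $\|v_k\|$ is larger, we get
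\[
|\varphi_l(a_+)-\varphi_l(a)|^2\le9\|a\|^2\one_{\{\|a\|>16\theta\}}\|v_k\|^2+9\|v_k\|^4\one_{\{\|v_k\|>16\theta\}}.
\]
Since $a$ is a function of $Y_l$, \eqref{eq:v} allows us to replace $\|v_k\|^2$ by $\|u_k\|^2$ in the expectation of the first term. Next, either $\|a\|\le2\|a_+\|$ or $\|a\|<2\|v_k\|$. Thus
\[
\|a\|^2\one_{\{\|a\|>16\theta\}}\le4\|a_+\|^2+4\|v_k\|^2\one_{\{\|v_k\|>8\theta\}}.
\]
Altogether,
\[
\bE|\varphi_l(a_+)-\varphi_l(a)|^2\le36\,\bE\big[\|a_+\|^2\|u_k\|^2\big]+45\,\bE\big[w_k^4\one_{\{w_k>8\theta\}}\big].
\]
Since $a_+$ is a function of $Y_{l+1}$, \eqref{eq:var} bounds the first expectation on the right by $4\tau2^{-l}\,\bE\|A_kz_{l+1}\|^2$. Summing over $k$ and using \eqref{eq:tail} completes the proof.
\end{proof}

\subsection{Proofs of the abstract results}

\begin{proof}[Proof of Theorem~\ref{thm:rip}]
In case (i), put $\kappa'=1$. Let $\cZ$ be a finite subset of $T=\{z\in T_s:\bE\|Az\|^2\le1\}$ that contains $0$, and let
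\[
D=\max_{z\in\cZ}\Big|\frac1m\sum_k\|A_kz\|^2-\bE\|Az\|^2\Big|.
\]
By symmetrization, and since $0\in\cZ$, we have $\bE D\le\frac4m\bE\max_{z\in\cZ}\sum_k\xi_k\|A_kz\|^2$. We apply Proposition~\ref{prop:chain} conditionally on the $A_k$, with $L$ such that $\epsilon^2\coloneqq2^{-L}\kappa's\le1$.

Clearly $\bE\rho^2\le m(1+\bE D)$. Since $e^x\le1+2x$ on $[0,1]$, we have $\bE\exp(\sum_k\|A_ke_i\|^2/\tau)\le\exp(2\kappa'm/\tau)$. By Jensen's inequality,
\[
\bE\max_i\sum_k\|A_ke_i\|^2\le2\kappa'm+\tau\log M\le3\kappa'm.
\]
The last step uses $\log M\le\log s+H\le3\ell H$ and the assumption on $m$. Thus $\bE V\le3\epsilon^2m$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:ED}
\bE D\lesssim\bigg(\sqrt{\frac{\tau HL}m}+\epsilon\min\Big\{1,\sqrt{\frac{\tau\log|\cZ|}m}\Big\}\bigg)\sqrt{1+\bE D}.
\end{equation}
Suppose that the bracket is at most $c'\delta$, for a small enough absolute constant $c'$. Then $\bE D\le\delta/100$. By \eqref{eq:sup}, $\|Az\|^2\le4\tau$ on $T$. Hence, for $C$ large, \eqref{eq:tal} gives
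\begin{equation}\label{eq:D}
\bP(D>\delta/18)\le\gamma.
\end{equation}

In case (ii), take the least $L\ge2$ with $\epsilon\le c'\delta/2$. Then $L\lesssim\ell$, so the bracket is at most $c'\delta$ for $C$ large, whatever $\cZ$ is. Letting $\cZ$ increase to a dense subset of $T$ proves the claim.

In case (i), we have $T=T_s$. Let $\cZ$ consist of $0$ and of a $1/4$-net, with at most $9^{2s}$ points, of the unit sphere of $\bC^S$ for each $S$ with $|S|=s$. Then $\log|\cZ|\lesssim sH$. Take $L=\lceil2\log_2s\rceil$, so that $\epsilon^2\le1/s$. The bracket in \eqref{eq:ED} is then $\lesssim\sqrt{\tau H\ell/m}$, so \eqref{eq:D} holds for $C$ large.

Let $G=\frac1m\sum_kA_k^*A_k-\bE A^*A$. On the event $D\le\delta/18$, each principal $s\times s$ submatrix of $G$ has norm at most $2D\le\delta/9$. Split $z\in T_s$ into blocks $z^{(i)}$ of $\lfloor s/2\rfloor\ge s/3$ entries, in order of decreasing modulus. Then
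\[
\sum_i\|z^{(i)}\|_2\le\|z\|_2+\sqrt{3/s}\,\|z\|_1\le3.
\]
Any two blocks are supported on at most $s$ coordinates in total. Therefore $|\langle Gz,z\rangle|\le\frac\delta9\big(\sum_i\|z^{(i)}\|_2\big)^2\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Remark~\ref{rem:bp}]
Put $\tau'=\tau/c_-$. For $z\in\ell^2(\Lambda)$, define
\[
A_kz=\sqrt{\frac{\kappa}{c_-f_\nu(t_k)}}\,F_{t_k}\Phi^*W^\zeta z,\qquad\|z\|_*=\sqrt{\frac\kappa{c_-}}\,\|F\Phi^*W^\zeta z\|,
\]
and let $\bA z=(A_kz)_k$. Then $\bE\|A_kz\|^2=\|z\|_*^2$. By Assumption~\ref{ass:qd},
\begin{equation}\label{eq:star}
\|z\|_*\ge\sqrt\kappa\,\|W^{\zeta-1}z\|_2\ge\|z\|_2,\qquad\|e_i\|_*^2\le\kappa c_+/c_-.
\end{equation}
By Assumption~\ref{ass:coh}, the $A_k$ satisfy \eqref{eq:cum} with $\tau'$. In view of \eqref{eq:m}, the conclusion of Theorem~\ref{thm:rip}(ii) with $\delta=1/32$ holds with probability at least $1-\gamma/2$. We work on this event.

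For $a\in\cH_2^m$, let $|a|_1=\frac1m\sum_k\|a_k\|$ and $|a|_2=(\frac1m\sum_k\|a_k\|^2)^{1/2}$. Consider the norm
\[
\cN(a)=\inf_{o\in\cH_2^m}\big(|a-o|_2+\sqrt{\tau'}\,|o|_1\big).
\]

\smallskip\noindent\emph{Step 1: a null space property.}
We claim that
\begin{equation}\label{eq:nsp}
\|z\|_*\le10\,\cN(\bA z)+\frac{\|z\|_1}{4\sqrt s},\qquad z\in\ell^2(\Lambda).
\end{equation}
By homogeneity, assume $\|z\|_*=1/4$. If $\|z\|_1\ge\sqrt s$, there is nothing to prove. Otherwise $z\in T_s$, so $1/32\le|\bA z|_2^2\le3/32$. By \eqref{eq:sup}, $\|A_kz\|\le\frac54\sqrt{\tau'}$ for all $k$. For every $o$,
\[
\tfrac1{32}\le|\bA z|_2^2\le|\bA z-o|_2|\bA z|_2+|o|_1\max_k\|A_kz\|\le\tfrac54\big(|\bA z-o|_2+\sqrt{\tau'}|o|_1\big).
\]
Hence $\cN(\bA z)\ge1/40$, which proves \eqref{eq:nsp}.

\smallskip\noindent\emph{Step 2: uniform recovery.}
Let $z^\dagger=W^{-\zeta}Px^\dagger$, $h=W^{-\zeta}\widehat x-z^\dagger$ and $v_k=\sqrt{\kappa/c_-}\,\varrho_k(Px^\dagger)$. Put
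\[
X=\|h\|_*,\qquad U=\frac{\|h\|_1}{\sqrt s},\qquad\sigma=\frac{\sigma_s(z^\dagger)_1}{\sqrt s},\qquad\eta'=|v_{O^c}|_2=\sqrt{\frac{\kappa}{c_-}}\,\eta.
\]
If $S$ indexes the $s$ largest entries of $z^\dagger$, then
\begin{equation}\label{eq:cone}
\frac{\|z^\dagger+h\|_1-\|z^\dagger\|_1}{\sqrt s}\ge\frac{\|h\|_1-2\|h_S\|_1}{\sqrt s}-2\sigma\ge U-2X-2\sigma.
\end{equation}
Multiply the functional in \eqref{eq:decoder} by $60\sqrt{\kappa/c_-}$. The minimality of $\widehat x$ and \eqref{eq:cone} give
\begin{equation}\label{eq:min}
U-2X-2\sigma+60\big(\cN(\bA h+v)-\cN(v)\big)\le0.
\end{equation}

Since $|O|\le m/(4\tau')$, every $a\in\cH_2^m$ satisfies
\[
|a|_2\ge\tfrac12|a_{O^c}|_2+\tfrac12|a_O|_2\ge\tfrac12|a_{O^c}|_2+\sqrt{\tau'}|a_O|_1.
\]
Applying this to $a-o$, we find $\cN(a)\ge\frac12\cN(a_{O^c})+\sqrt{\tau'}|a_O|_1$. We take $a=\bA h+v$ and put $E=\sqrt{\tau'}|(\bA h)_O|_1$. The triangle inequality gives
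\[
\cN(a_{O^c})\ge\cN(\bA h)-E-\eta',\qquad\sqrt{\tau'}|a_O|_1\ge\sqrt{\tau'}|v_O|_1-E\ge\cN(v)-\eta'-E.
\]
By \eqref{eq:sup} and the bound on $|O|$, we have $E\le(X+U)/360$. With \eqref{eq:nsp}, this yields
\[
60\big(\cN(\bA h+v)-\cN(v)\big)\ge30\,\cN(\bA h)-90E-90\eta'\ge\tfrac{11}4X-U-90\eta'.
\]
Substituting in \eqref{eq:min}, we obtain $\frac34X\le2\sigma+90\eta'$. By \eqref{eq:star}, this implies \eqref{eq:uniform}.

For the constrained decoder of Remark~\ref{rem:bp}, the left-hand side of \eqref{eq:cone} is nonpositive, so $U\le2X+2\sigma$. Feasibility gives $\cN(\bA h)\le|\bA h|_2\le2\sqrt{\kappa/c_-}\,\eta$, with an extra factor $c_\nu^{-1/2}$ in the unweighted case. Then \eqref{eq:nsp} gives $X\le\sigma+20\,\cN(\bA h)$, which proves the remark.

\smallskip\noindent\emph{Step 3: a fixed signal.}
By \eqref{eq:noise}, $\|\varrho_k(Px^\dagger)\|\le G(t_k)$, where
\[
G(t)=f_\nu(t)^{-1/2}\big(\|F_t\Phi^*P^\perp x^\dagger\|+w(t)\big).
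\]
By Assumption~\ref{ass:qd}, $\|G\|_{L^2(\nu)}\le\eta_0\coloneqq\sqrt{c_+}\,2^{-bj_0}r+\beta$. If $\eta_0=0$, then $\eta=0$ almost surely. Otherwise, put
\[
\chi=\frac1{360\tau'},\qquad Z_k=\min\Big\{\frac{\chi\,G(t_k)^2}{3\eta_0^2},1\Big\}.
\]
Then $\bE e^{Z_k}\le1+2\bE Z_k\le e^{2\chi/3}$. By Markov's inequality and \eqref{eq:m},
\[
\bP\Big(\sum_kZ_k>\chi m\Big)\le e^{-\chi m/3}\le\gamma/2.
\]
Outside this event, the set $O=\{k:Z_k=1\}$ has at most $\chi m$ elements, and $\frac1m\sum_{k\notin O}G(t_k)^2\le3\eta_0^2$. Hence \eqref{eq:uniform} holds with $\eta\le\sqrt3\,\eta_0$. Finally,
\[
2^{\alpha bj_0}\|W^{-\alpha}(x^\dagger-\widehat x)\|_2\le2^{bj_0}\|W^{-1}(Px^\dagger-\widehat x)\|_2+r,
\]
and $2^{bj_0}/\sqrt\kappa=2^{\zeta bj_0}$. This proves \eqref{eq:fixed}.
\end{proof}

\subsection{Proofs of the lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n=\lfloor\log_2M\rfloor$, $a=\lfloor\log_2s\rfloor$ and $J=a(n-a+1)$. Then $J\ge n$ and $J\gtrsim\log s\log(eM/s)$. Give $\cD=[0,1]\times\bF_2^n\times\bF_2$ the uniform probability, and write $t=(u,x,x')$. Choose $M$ characters $\chi_i$ of $\bF_2^n\times\bF_2$, including all those that depend on $x$ only. The functions
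\[
\psi_i(t)=K\one_{\{u\le K^{-2}\}}\chi_i(x,x')
\]
are orthonormal and bounded by $K$.

Let $E\subset\bF_2^n$ be an affine subspace of codimension $a$. The set $\widetilde E=[0,K^{-2}]\times E\times\bF_2$ has measure $p=K^{-2}2^{-a}\le\min\{1/2,\,2/(K^2s)\}$. Its indicator is a combination of $2^a\le s$ of the $\psi_i$. Let $N_E$ be the number of samples in $\widetilde E$. The coefficient vector $z$ of $p^{-1/2}\one_{\widetilde E}$ is then an $s$-sparse unit vector with
\[
\frac1m\sum_k|A_kz|^2=\frac{N_E}{mp}.
\]

For $0<\vartheta\le1$, consider the probability density
\[
h_E(t)=1-\vartheta\,\one_{\{u\le K^{-2}\}}\frac{\one_E(x)-2^{-a}}{1-2^{-a}},
\]
which equals $1-\vartheta$ on $\widetilde E$. Let $\bP_\vartheta$ be the law of the samples when $E$ is chosen uniformly and the $t_k$ are then drawn independently from $h_E$. We claim that, for an absolute constant $c_0>0$,
\begin{equation}\label{eq:tv}
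\vartheta^2mp\le c_0J\quad\Longrightarrow\quad|\bP_\vartheta(\mathcal E)-\bP(\mathcal E)|\le1/4\ \text{ for every event }\mathcal E.
\end{equation}

The density $\cL=\diff\bP_\vartheta/\diff\bP$ satisfies $\bE\cL^2=\bE_{E,E'}(\int h_Eh_{E'})^m$, where $E,E'$ are independent and uniform, and
\[
0\le\int h_Eh_{E'}=1+\vartheta^2K^{-2}\,\frac{2^{-n}|E\cap E'|-4^{-a}}{(1-2^{-a})^2}.
\]
The linear functionals that are constant on $E$ form an $a$-dimensional space, and likewise for $E'$. Let $i$ be the dimension of the intersection of these two spaces. Given the spaces, $E\cap E'$ is nonempty with probability $2^{-i}$, and in that case it has dimension $n-2a+i\ge0$. The integral is at most $1$ if $i=0$ or $E\cap E'=\emptyset$. Otherwise it is at most $1+4\vartheta^2p\,2^{i-a}$.

The number of $i$-dimensional subspaces of $\bF_2^a$ lies between $2^{i(a-i)}$ and $4\cdot2^{i(a-i)}$. By a union bound, the two spaces share such a subspace with probability at most $16\cdot2^{2i(a-i)-i(n-i)}$. Hence a given value $i\ge1$ occurs together with $E\cap E'\neq\emptyset$ with probability at most $16\cdot2^{-w_i}$, where
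\[
w_i=i(n-2a+i+1).
\]
Over the possible values $i\ge1$, the $w_i$ are distinct positive integers. With $j=a-i$, we have
\[
J=(i+j)(n-2a+i+1+j)\le(1+j)^2w_i\le\tfrac94\,2^jw_i.
\]
If $\vartheta^2mp\le c_0J$, it follows that
\[
\bE\cL^2-1\le16\sum_{w\ge1}2^{-w}(e^{9c_0w}-1)\le1/4
\]
for $c_0$ small. Then $\frac12\bE|\cL-1|\le1/4$, which proves \eqref{eq:tv}.

We now prove (i). For $c$ small, either $mp\le c_0J$ or $mp\log4<\log(1/\gamma)$. In the first case we use \eqref{eq:tv} with $\vartheta=1$. Under $\bP_1$, some $N_E$ vanishes almost surely, so under $\bP$ this has probability at least $3/4$. In the second case, any fixed $E$ satisfies $\bP(N_E=0)=(1-p)^m\ge4^{-mp}>\gamma$.

For (ii), the case $mp\le c_0J$ has just been settled. Otherwise, define $\vartheta<1$ by $\vartheta^2mp=c_0J$. For $c$ small we have $\vartheta>2\delta$, and for $M_0$ large we have $c_0J\ge16$. When the samples are drawn from $h_E$, the count $N_E$ has mean $(1-\vartheta)mp$ and variance at most $mp$. By Chebyshev's inequality,
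\[
\bP_\vartheta\big(\min_EN_E\le(1-\vartheta/2)mp\big)\ge1-\frac4{\vartheta^2mp}\ge\frac34.
\]
The claim follows from \eqref{eq:tv}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kappa}]
Let $Q\ge\max\{4m^2,s\}$ be an integer. Give $\cD=[0,1]\times\bZ_Q\times\{\pm1\}$ the uniform probability, take $f_\nu=1$, and write $t=(u,g,\sigma)$. Use $Q$ indices at scale $0$ and one at scale $j_0$, with
\[
F_t\phi_{0,n}=B\one_{\{u\le B^{-2}\}}e^{2\pi\mathrm i ng/Q},\qquad F_t\phi_{j_0,0}=2^{-bj_0}B\one_{\{u\le B^{-2}\}}\sigma.
\]
Then $c_\pm=1$, and \eqref{eq:oldcoh} holds with $d=b$. With probability at least $3/4$, the $g_k$ are distinct and the number $m'$ of samples with $u_k\le B^{-2}$ is at most $8m/B^2$.

Consider the function on $\bZ_Q$ that equals $-\sigma_k$ at $g_k$ for these $m'$ samples and vanishes elsewhere. Write it as $\sum_nx_{0,n}e^{2\pi\mathrm i ng/Q}$. By Cauchy--Schwarz and Parseval, $\sum_n|x_{0,n}|\le\sqrt{m'}$. Set $x_{j_0,0}=2^{bj_0}$. All measurements of $x$ vanish, and a decoder with the stated property must return $0$ on zero data. This would give
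\[
\sqrt\kappa\le\|W^{-\zeta}x\|_2\le C\sqrt{m'/s}\le C\sqrt{8m/(B^2s)},
\]
contrary to the assumption on $m$.
\end{proof}

\appendix
\section{Probabilistic tools}\label{app}

\subsection*{Mutual information}
We write $\KL(Q\|Q')=\int\log(\diff Q/\diff Q')\,\diff Q$. The mutual information $I(X;Y)$ is the relative entropy of the joint law of $(X,Y)$ with respect to the product of its marginals. The following facts hold on standard Borel spaces \cite{PW}. The chain rule states that $I(X;Y,Z)=I(X;Z)+I(X;Y\mid Z)$. The data processing inequality states that $I(X;Z)\le\min\{I(X;Y),I(Y;Z)\}$ for a Markov chain $X\to Y\to Z$. For every probability kernel $Q_Z$,
\begin{equation}\label{eq:golden}
I(X;Y\mid Z)\le\bE\,\KL\big(\mathrm{Law}(Y\mid X,Z)\,\|\,Q_Z\big).
\end{equation}

If $\xi$ is uniform on $\{\pm1\}^m$ and $X$ is a bounded random vector in $\bR^m$, then
\begin{equation}\label{eq:MI}
\bE\langle\xi,X\rangle\le\sqrt{2I(\xi;X)\,\bE\|X\|_2^2}.
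\end{equation}
Indeed, for $a>0$ the exponential of $a\langle\xi,X\rangle-a^2\|X\|_2^2/2$ has mean at most $1$ under the product of the marginals. The Donsker--Varadhan inequality $\int f\,\diff Q\le\KL(Q\|Q')+\log\int e^f\diff Q'$ gives $a\bE\langle\xi,X\rangle\le I(\xi;X)+a^2\bE\|X\|_2^2/2$. It remains to optimize in $a$.

\subsection*{Khintchine's inequality}
Let the $\xi_i$ be independent uniform signs or independent standard real Gaussians, and let the $a_i$ be finitely many vectors in a Hilbert space. For each integer $n\ge1$,
\begin{equation}\label{eq:khin}
\bE\Big\|\sum_i\xi_ia_i\Big\|^{2n}\le\Big(n\sum_i\|a_i\|^2\Big)^n.
\end{equation}
For real scalars this holds with the constant $(2n-1)!!\le n^n$. The general case follows by expanding the squared norm in real coordinates and using Minkowski's inequality in $L^n$.

\subsection*{Talagrand's inequality}
Let $X_1,\dots,X_m$ be independent copies of $X$. Let $D$ be the maximum of $|\frac1m\sum_kf(X_k)-\bE f(X)|$ over finitely many functions with $0\le f\le U$ and $\bE f(X)\le1$. Their variances are at most $U$, so \cite{Bous} gives, with probability at least $1-\gamma$,
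\begin{equation}\label{eq:tal}
D\le2\,\bE D+C\sqrt{\frac{U\log(1/\gamma)}m}+C\,\frac{U\log(1/\gamma)}m,
\end{equation}
where $C$ is an absolute constant.

\end{document}
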